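\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\AGL}{AGL}
\newcommand{\PGaL}{\mathrm{P}\Gamma\mathrm{L}}

\begin{document}

\title[Value sets of polynomials over finite fields]{Value sets of polynomials over finite fields: the Schur--Davenport problem and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two rational polynomials with the same value set modulo infinitely many primes have the form $h\circ u$ and $h\circ v$, where $u$ and $v$ are compositions of linear and Dickson polynomials. When one of the two polynomials is linear, this is Schur's conjecture. The result follows from a structure theorem for inclusions of value sets, which holds over every sufficiently large finite field and for all polynomials of degree prime to the characteristic, decomposable or not. We give applications to Davenport pairs over finite fields and to Fried's generalized Schur problem on families of polynomials whose values cover a field.
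\end{abstract}
\maketitle

\section{Introduction and main results}

Let $f,g\in\Q[X]$ be nonconstant. Two classical questions concern their value sets modulo primes $p$. The first asks when $f(\F_p)=\F_p$ for infinitely many $p$. Schur's conjecture, proved by Fried \cite{Fr70} (see also \cite{Tu,Mu97}), says that $f$ must then be a \emph{Dickson composite}. By this we mean a composition of linear polynomials and Dickson polynomials $D_n(X,a)$, where
\[
D_n(X+a/X,a)=X^n+(a/X)^n .
\]
The value $a=0$, which gives $X^n$, is allowed. The second question, due to Davenport, asks when $f(\F_p)=g(\F_p)$ for almost all $p$. It was answered by Fried \cite{Fr73} for indecomposable $f$, and by M\"uller \cite{Mu98} for compositions of two indecomposables.

Both are contained in what we call the \emph{Schur--Davenport problem}: how are $f$ and $g$ related if $f(\F_p)=g(\F_p)$ for \emph{infinitely many} $p$? Over a finite field, Aitken, Fried and Holt \cite{AFH} call $(f,g)$ a \emph{Davenport pair} if the value sets agree over infinitely many finite extensions, and a \emph{strong} Davenport pair if they agree over all of them. They study how the two notions are related when $f$ is indecomposable; see also \cite{Gu}. A further extension of Schur's question is the \emph{generalized Schur problem} \cite{Fr74}, which concerns finite families of polynomials whose value sets together cover the field.

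We prove the analogue of Schur's conjecture for these problems, with no restriction on the number or the type of the composition factors. Call a nonconstant polynomial \emph{tame} if its degree is not divisible by the characteristic. Two indecomposable polynomials $w,w'\in k[X]$ are \emph{twins} if $w(X)-t$ and $w'(X)-t$ have the same splitting field over $k(t)$, and the Galois group acts on the two sets of roots in one of the following ways:
\begin{itemize}
\item as on the points and the hyperplanes of a projective space, with socle $\PSL_d(Q)$, $d\ge3$;
\item as $\PSL_2(11)$ on the points and the blocks of the biplane with $11$ points.
\end{itemize}
These are the familiar examples from \cite{Fr73}. A pair $(F,F')$ is \emph{matched} if $F=F'$, or if $F=h\circ w$ and $F'=h\circ w'$ with twins $w,w'$. A matched pair over a finite field is a strong Davenport pair.

\begin{theorem}\label{thm:main}
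For every $n$ there is a constant $q_0(n)$ such that the following hold for all $q\ge q_0(n)$ and all tame polynomials over $\F_q$ whose degrees add up to at most $n$.
\begin{itemize}
\item[a)] If $g(\F_q)\subseteq f(\F_q)$, then there are decompositions
\begin{equation}\label{eq:shape}
f=F\circ u,\qquad g=F'\circ v
\end{equation}
over $\F_q$, where $(F,F')$ is matched and $u$ is a Dickson composite.
\item[b)] If $g(\F_q)=f(\F_q)$, then \eqref{eq:shape} holds with both $u$ and $v$ Dickson composites.
\item[c)] If $g(\F_q)\subseteq f_1(\F_q)\cup\dots\cup f_r(\F_q)$, then $g(\F_q)$ is already covered by the value sets of those $f_i$ for which $f_i=F_i\circ u_i$ and $g=F_i'\circ v_i$, with $(F_i,F_i')$ matched and $u_i$ a composition of linear, Dickson and quartic polynomials.
\end{itemize}
\end{theorem}

Over $\Q$ there are no twins, and the result takes the following form. Schur's conjecture is the case $g=X$.

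\begin{corollary}\label{cor:Q}
Let $f,g\in\Q[X]$ be nonconstant.
\begin{itemize}
\item[a)] If $g(\F_p)\subseteq f(\F_p)$ for infinitely many primes $p$, then $f=h\circ u$ and $g=h\circ v$, where $h,u,v\in\Q[X]$ and $u$ is a Dickson composite.
\item[b)] If $g(\F_p)=f(\F_p)$ for infinitely many primes $p$, then the same holds with both $u$ and $v$ Dickson composites.
\end{itemize}
If $f$ and $g$ have no composition factor of degree $2$ or $3$, then the converses of a) and b) hold as well.
\end{corollary}

Our first application determines which composition factors are needed in the generalized Schur problem.

\begin{corollary}\label{cor:cover}
Let $f_1,\dots,f_r\in\Q[X]$ be nonconstant. For all but finitely many of the primes $p$ with $\bigcup_i f_i(\F_p)=\F_p$, the field $\F_p$ is already covered by the value sets of those $f_i$ which are compositions of linear, Dickson and quartic polynomials.
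\end{corollary}

Quartics cannot be omitted here or in Theorem \ref{thm:main}c); see Section \ref{sec:quartic}. The second application compares Davenport pairs with strong ones. Recall that a polynomial over $\F_q$ is \emph{exceptional} if it permutes infinitely many finite extensions of $\F_q$.

\begin{corollary}\label{cor:DP}
Let $(f,g)$ be a Davenport pair of tame polynomials over any finite field $\F_q$. Then $f=F\circ u$ and $g=F'\circ v$ over $\F_q$, with $(F,F')$ matched and $u,v$ Dickson composites. In particular, polynomials $f,g$ of degrees prime to $q(q^2-1)$ form a Davenport pair if and only if they arise from a matched pair by composing on the right with exceptional polynomials.
\end{corollary}

When the last factor of $F$ has alternating or symmetric monodromy, $F$ can be cancelled altogether. Call a polynomial \emph{trimmed} if it has no nonlinear right factor which is a Dickson composite.

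\begin{theorem}\label{thm:cancel}
Let $F=h\circ w\in\F_q[X]$ be tame and trimmed, where $w$ has degree $e\ge6$ and geometric monodromy group $A_e$ or $S_e$. Let $u$ be a tame Dickson composite, let $g$ be tame, and let $q$ be sufficiently large in terms of the degrees. Then $g$ and $F\circ u$ have the same value set on $\F_q$ if and only if $g=F\circ v$ for a Dickson composite $v$ with $v(\F_q)=u(\F_q)$.
\end{theorem}

Like Schur's conjecture, Theorem \ref{thm:main} is in general a necessary condition only. We do not determine exactly which pairs of Dickson composites $(u,v)$ occur when their degrees have a factor in common with $q^2-1$, or, over $\Q$, with $6$. Section \ref{sec:quintic} shows that in this range $u$ and $v$ need not have the same value set.

\subsubsection*{Ideas of proof}
After removing Dickson factors from the right of $f$, we are left with a trimmed polynomial $F=h\circ w$. We show that its monodromy group contains a full direct power $V$ of the socle of the monodromy group of $w$. If the stabilizer of a root of $g(X)-t$ induces all of $V$, we use $V$ to remove the fixed points of a Frobenius element at infinity. This produces a value of $g$ which is not a value of $f$. Otherwise the cyclic inertia group at infinity leaves so few possibilities for the action of $V$ that $h$ and $w$ can be recognized inside $g$.

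The technique of playing the size of a block kernel against the inertia at infinity of a second function is used for reducibility problems by Behajaina, K\"onig and Neftin \cite{BKNa} and by K\"onig \cite{Ko}. Large kernel theorems in characteristic $0$ were proved in \cite{KNR}, and for compositions of length two in \cite{BKNb}. Proposition \ref{prop:kernel} is a statement of this kind for an arbitrary left factor in any characteristic, and its treatment of nonabelian socles follows \cite{KN}. The translation of value sets into fixed points on a coset is standard, cf.\ \cite{AFH}. The classification of finite simple groups enters through Theorem \ref{thm:indec}.

\section{Some prerequisites}

Throughout, $k$ is a finite field or a number field, and all polynomials are tame. For a finite group $H$, we write $H^{(\infty)}$ for the last term of its derived series.

\subsection{Monodromy groups}\label{sec:mon}
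Given finitely many polynomials $f\in k[X]$, let $\Omega$ be the joint splitting field of the $f(X)-t$ over $k(t)$. Put $A=\Gal(\Omega/k(t))$, and let $G=\Gal(\Omega\bar k/\bar k(t))\trianglelefteq A$. We write $R_f$ for the set of roots of $f(X)-t$. The image of $G$ in $\Sym(R_f)$ is the geometric monodromy group of $f$.

Fix a place of $\Omega$ over $t=\infty$. Its inertia group is cyclic, say $\langle\sigma\rangle\le G$, and is transitive on each $R_f$. Its decomposition group $D$ normalizes $\langle\sigma\rangle$, and $DG=A$.

Every block system of $G$ on $R_f$ consists of the orbits of a subgroup of $\langle\sigma\rangle$. So there is at most one system of each block size, and it is therefore $A$-invariant. By L\"uroth's theorem, block systems correspond to decompositions $f=h\circ w$, up to inserting a linear polynomial and its inverse. In particular, decompositions over $\bar k$ descend to $k$. The blocks are the \emph{fibers} $\{x: w(x)=s\}$, $s\in R_h$. The stabilizer $G_s$ acts on the fiber over $s$ as the geometric monodromy group of $w$, and $\sigma^{\deg h}$ acts on every fiber as a full cycle.

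\subsection{Indecomposable polynomials}
The following combines the classification of primitive groups containing a full cycle \cite{Jo} with the description of tame polynomials of prime degree with solvable monodromy \cite{Mu97,Tu}.

\begin{theorem}\label{thm:indec}
Let $w\in k[X]$ be indecomposable of degree $e$, with geometric monodromy group $\Gamma$. Then $w$ is of one of the following types.
\begin{itemize}
\item[(D)] $e$ is prime, $\Gamma\le\AGL_1(e)$, and $w$ is a Dickson polynomial composed on both sides with linear polynomials over $k$.
\item[(Q)] $e=4$ and $\Gamma=S_4$.
\item[(N)] $\Gamma$ is almost simple with $2$-transitive socle $S$, and $\Gamma/S$ is solvable. Here $S$ is $A_e$, or $\PSL_d(Q)$ acting on $e=(Q^d-1)/(Q-1)$ points, or $\PSL_2(11)$ or $M_{11}$ with $e=11$, or $M_{23}$ with $e=23$.
\end{itemize}
Moreover, for $d\ge3$ every full cycle in $\PGaL_d(Q)$ is a Singer cycle.
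\end{theorem}

Thus a polynomial is trimmed if and only if it has no right factor of type (D). Its monodromy group is solvable if and only if it is a composition of linear, Dickson and quartic polynomials. In type (N), we say that $S$ is \emph{of design type} if it is $\PSL_2(11)$ with $e=11$, or $\PSL_d(Q)$ with $d\ge3$ acting on points.

\begin{lemma}\label{lem:aut}
Let $w$ be of type (N) and let $\tau\in\Gamma$ be an $e$-cycle. Let $\widehat S$ be the normalizer of $S$ in $S_e$, regarded as a subgroup of $\Aut(S)$.
\begin{itemize}
\item[a)] If $S$ is of design type, then no element of $\widehat S$ inverts $\tau$.
\item[b)] The centralizer of $\tau$ in $\Aut(S)$ is $\langle\tau\rangle$.
\item[c)] Let $w'$ be indecomposable of degree $e$, and suppose that $w(X)-t$ and $w'(X)-t$ have the same splitting field over $k(t)$. Then $w'=w\circ\lambda$ with $\lambda\in k[X]$ linear, or $w$ and $w'$ are twins.
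\end{itemize}
\end{lemma}

\begin{proof}
a) For $\PSL_2(11)$ we have $\widehat S=S$, and the normalizer of $\langle\tau\rangle$ has order $55$. Let $S=\PSL_d(Q)$, where $Q=\ell^a$ with $\ell$ prime. The normalizer of $\langle\tau\rangle$ in $\widehat S=\PGaL_d(Q)$ acts on $\langle\tau\rangle$ by the maps $\tau\mapsto\tau^{\ell^j}$. Since $e>Q^{d/2}+1$, the order of $\ell$ modulo $e$ is $ad$. So $\ell^j\equiv-1\pmod e$ would imply $e\mid \ell^{ad/2}+1$, contradicting the same inequality.

b) A full cycle is self-centralizing in $S_e$, so we only need to exclude automorphisms $\alpha\notin\widehat S$. These exist only if $(S,e)=(A_6,6)$ or $S$ is of design type. In the first case, $\alpha$ induces an outer automorphism of $S_6$ and so moves the class of $6$-cycles. In $\PGL_2(11)$, a subgroup of order $11$ is self-centralizing. For $\PSL_d(Q)$, the polarity $\delta$ given by the trace form of $\F_{Q^d}$ inverts $\tau$. If $\alpha$ centralized $\tau$, then $\alpha\delta\in\widehat S$ would contradict a).

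c) In the list of Theorem \ref{thm:indec}, the pair $(S,e)$ determines $S$ as a permutation group. So the actions of $S$ on $R_w$ and $R_{w'}$ differ by some $\alpha\in\Aut(S)$. If $\alpha\in\widehat S$, there is a unique $S$-equivariant bijection $R_w\to R_{w'}$. By uniqueness it commutes with the whole Galois group, whence $w'=w\circ\lambda$. If $\alpha\notin\widehat S$, the case $(A_6,6)$ is impossible, because $\sigma$ is a $6$-cycle in both actions. In the remaining cases $w$ and $w'$ are twins.
\end{proof}

The incidence matrix of a symmetric design is invertible, so twins have the same permutation character. By induction of characters, $A$ has the same permutation character on $R_F$ and $R_{F'}$ for every matched pair $(F,F')$.

Next, let $w$ be of type (Q). After a translation of the variable,
\[
w=\lambda(X^4+aX^2+bX)+\mu,\qquad \lambda b\ne0 .
\]
Let $x_1,\dots,x_4$ be the roots of $w(X)-s$. Then $z=(x_1+x_2)^2$ is a root of the cubic resolvent, whose equation can be written as
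\begin{equation}\label{eq:res}
s=\mu+\frac{\lambda}{4}\Bigl(\frac{b^2}{z}-(z+a)^2\Bigr).
\end{equation}
The cubic extension $k(z)/k(s)$ corresponds to the action of $S_4$ on the three involutions of its socle.

\begin{lemma}\label{lem:res}
The extension $k(z)/k(s)$ determines $w$ up to a linear change of variable over $k$.
\end{lemma}

\begin{proof}
Let $w'$, with data $\lambda',a',b',\mu',z'$, give the same extension. Both $z$ and $z'$ have their zero at the simple pole of $s$ and their pole at the double pole of $s$. Hence $z'=cz$ with $c\in k^\times$. Comparing coefficients in \eqref{eq:res} gives $\lambda'=\lambda/c^2$, $a'=ca$, $b'^2=c^3b^2$ and $\mu'=\mu$. Then $\kappa=b'/(cb)$ satisfies $\kappa^2=c$ and $w'(\kappa X)=w(X)$.
\end{proof}

\subsection{Polynomial decompositions}
We need the following consequence of Ritt's second theorem, which was proved in arbitrary characteristic by Zannier \cite{Za}.

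\begin{theorem}\label{thm:ritt}
Let $P_1\circ Q_1=Q_2\circ P_2$ be tame, where $\deg P_1=\deg P_2$ and $\deg Q_1=\deg Q_2$ are coprime and $1<\deg P_1<\deg Q_1$. Then $P_1$ and $P_2$ are Dickson polynomials composed on both sides with linear polynomials over $\bar k$.
\end{theorem}

\begin{lemma}\label{lem:trim}
If $u$ is a Dickson composite, then every trimmed left factor $F$ of $E\circ u$ is a left factor of $E$.
\end{lemma}

\begin{proof}
By induction we may assume that $u$ is of type (D), of degree $\ell$. Let $x\in R_{E\circ u}$, and let $H_1,H_2\ge G_x$ be the stabilizers of the images of $x$ in $R_E$ and $R_F$. Suppose that $H_1\not\le H_2$, so that $H_1\cap H_2=G_x$. Since $H_i=G_x(H_i\cap\langle\sigma\rangle)$, the product $H=H_1H_2$ is a group. Moreover $H/H_2\cong H_1/G_x$ as $H_1$-sets.

The cyclic groups $H_1\cap\langle\sigma\rangle\le H\cap\langle\sigma\rangle$ are both transitive on these $\ell$ points, so they induce the same permutation group. As $H=H_1(H\cap\langle\sigma\rangle)$, the same is true of $H_1$ and $H$. Hence $F$ has a right factor of type (D), a contradiction.
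\end{proof}

\subsection{Value sets and cosets}
Let $\Phi$ be a coset of $G$ in $A$. We say that $f_1,\dots,f_r$ \emph{cover $g$ on $\Phi$} if every element of $\Phi$ with a fixed point in $R_g$ has a fixed point in some $R_{f_i}$.

\begin{lemma}\label{lem:cheb}
Let $k=\F_q$, and let $\Phi$ be the coset which acts as the $q$-th power map on the constants of $\Omega$. If $f_1,\dots,f_r$ cover $g$ on $\Phi$, then $g(k)\subseteq\bigcup_i f_i(k)$. The converse holds if $q$ is sufficiently large in terms of the sum of the degrees.
\end{lemma}

\begin{proof}
Let $y\in R_g$ and $y_0\in k$. A Frobenius element of $\Omega/k(y)$ at a place over $y=y_0$ lies in $\Phi$ and fixes $y$. So it fixes some $x\in R_{f_i}$. The residue $x_0$ of $x$ then lies in $k$, and $f_i(x_0)=g(y_0)$.

For the converse, note that $|A|$, the genus of $\Omega$ and the number of critical values are bounded in terms of the sum of the degrees. Let $q$ be large. By the Chebotarev density theorem \cite[Chapter 6]{FJ}, each $\gamma\in\Phi$ is a Frobenius element over some $t_0\in k$ which is not a critical value of any of the polynomials. For each of these polynomials $f$, the element $\gamma$ has a fixed point in $R_f$ if and only if $t_0\in f(k)$.
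\end{proof}

In particular, matched pairs are strong Davenport pairs. Fixed points will be removed by means of the following standard observation.

\begin{lemma}\label{lem:der}
Let $S$ be $2$-transitive on a finite set $\Delta$ with $|\Delta|\ge2$, and let $\gamma\in\Sym(\Delta)$. Then $\gamma S$ contains an element without fixed points.
\end{lemma}

\begin{proof}
By transitivity, the average number of fixed points on $\gamma S$ is $1$. By $2$-transitivity, some element of $\gamma S$ has at least two.
\end{proof}

We will prove the main theorem in the following more flexible form.

\begin{theorem}\label{thm:coset}
Let $\Phi$ be any coset of $G$ in $A$.
\begin{itemize}
\item[a)] Let $f=F\circ u$, with $F$ trimmed and $u$ a Dickson composite. If $f$ covers $g$ on $\Phi$, then $g=F'\circ v$ over $k$, where $F'$ is trimmed and $(F,F')$ is matched.
\item[b)] If in addition $g$ covers $f$ on $\Phi$, then $v$ is a Dickson composite.
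\item[c)] Suppose that $f_1,\dots,f_r$ cover $g$ on $\Phi$. Then so do those $f_i$ for which $f_i=F_i\circ u_i$ and $g=F_i'\circ v_i$ over $k$, with $(F_i,F_i')$ matched and $u_i$ of solvable monodromy.
\end{itemize}
\end{theorem}

Every $f$ can be written as in a), possibly with $F$ linear. So Theorem \ref{thm:main} follows from Theorem \ref{thm:coset} and Lemma \ref{lem:cheb}.

\section{Varying the field: Deriving Corollaries \ref{cor:Q}--\ref{cor:DP} from Theorem \ref{thm:coset}}

\begin{proof}[Proof of Corollaries \ref{cor:Q} and \ref{cor:cover}]
Take $k=\Q$. For all but finitely many primes $p$, the Galois group over $\F_p(t)$ of the reduced polynomials is identified with a subgroup of $A$, compatibly with the actions on the roots, and its geometric subgroup is $G$. This is the usual consequence of the Bertini--Noether theorem, cf.\ \cite{FJ}. Thus the coset of Lemma \ref{lem:cheb} is a coset $\Phi_p$ of $G$ in $A$. For large $p$, an inclusion of value sets modulo $p$ is equivalent to the corresponding covering property on $\Phi_p$. Corollary \ref{cor:cover} is now Theorem \ref{thm:coset}c) with $g=X$.

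Parts a) and b) of Corollary \ref{cor:Q} follow in the same way, once twins over $\Q$ are excluded. The argument for this is Fried's \cite{Fr73}. The decomposition group at infinity acts on the inertia group through the cyclotomic character. So the monodromy group over $\Q$ of a polynomial contains an element which inverts a full cycle. By Lemma \ref{lem:aut}a), this is impossible for design type.

For the converses, our assumption implies that $n=\deg(u)\deg(v)$ is prime to $6$. There are infinitely many primes $p\equiv2\pmod n$, and they satisfy $\gcd(n,p^2-1)=1$. A Dickson polynomial of degree prime to $p^2-1$ permutes $\F_p$. For almost all of these primes, we therefore have $f(\F_p)=h(\F_p)\supseteq g(\F_p)$, with equality in case b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DP}]
Take $k=\F_q$, and choose a large $j$ with $f(\F_{q^j})=g(\F_{q^j})$. The Galois group over $\F_{q^j}(t)$ is a subgroup of $A$ containing $G$. By Lemma \ref{lem:cheb}, $f$ and $g$ cover each other on some coset of $G$ in $A$. Theorem \ref{thm:coset} gives the decompositions over $\F_q$.

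If $n=\deg(f)\deg(g)$ is prime to $q(q^2-1)$, then $u$ and $v$ permute $\F_{q^j}$ whenever $q^j\equiv q\pmod n$, so they are exceptional. Conversely, any two exceptional polynomials simultaneously permute infinitely many extensions. Indeed, by Lemma \ref{lem:cheb} each of them covers $X$ on the coset $\varphi^iG$ for some $i\ge1$, where $\varphi G$ is the Frobenius coset. Every element of $\varphi^iG$ then fixes exactly one root, since the average number of fixed roots on any coset of $G$ is $1$. Hence every element of $\varphi G$ fixes at most one root, and so exactly one. Thus both polynomials permute $\F_{q^j}$ for all $j\equiv1\pmod{|A|}$. Composing a matched pair with them gives a Davenport pair.
\end{proof}

\section{Proof of Theorem \ref{thm:coset}}

In the first two subsections, $F=h\circ w$ is trimmed, $w$ is indecomposable of degree $e$, and $m=\deg h$. Thus $w$ is of type (Q) or (N). Let $\Gamma$ be its geometric monodromy group and $S$ the socle of $\Gamma$; in type (Q), this is the Klein four-group. Let $\overline G$ be the image of $G$ in $\Sym(R_F)$, and let $K$ be the normal closure of $\sigma^m$ in $\overline G$. For $s\in R_h$, let $S_s\le\Sym(R_F)$ be the copy of $S$ which acts on the fiber over $s$ and fixes all other roots. Put
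\[
V=\prod_{s\in R_h}S_s .
\]

\subsection{Full kernels}

\begin{proposition}\label{prop:kernel}
The group $V$ is contained in $\overline G$, and it is the unique minimal normal subgroup of $\overline G$. In type (Q), the $S_s$ are pairwise nonisomorphic irreducible $\F_2[K]$-modules.
\end{proposition}

\begin{proof}
The group $K$ preserves each fiber and acts on it as a normal subgroup of $\Gamma$ containing an $e$-cycle. This subgroup contains $S$, and in type (Q) it equals $S_4$.

In both types we will exclude a certain block of size $N>1$ in $R_h$. For such a block and an element $s$ in it, we use the following notation. We write $h=h_0\circ B$ with $\deg B=N$, and put $t_0=B(s)$ and $\sigma_0=\sigma^{m/N}$. The stabilizer of the block is $G_{t_0}=G_s\langle\sigma_0\rangle$.

\smallskip
\emph{Type (N).} The group $K^{(\infty)}$ is a subdirect subgroup of $V$. As $S$ is nonabelian simple, it is a direct product of diagonal copies of $S$, one for each part of a partition of $R_h$ (Scott's lemma; see \cite[Section 3]{KN}). This partition is a block system. Suppose that its blocks have size $N>1$.

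Conjugation on the diagonal factor belonging to $s$ gives a homomorphism $\rho\colon G_{t_0}\to\Aut(S)$ which extends $G_s\to\Gamma$. The element $\tau=\rho(\sigma_0)^N$ is an $e$-cycle, so $\rho(\sigma_0)\in\langle\tau\rangle$ by Lemma \ref{lem:aut}b). Hence $\gcd(N,e)=1$ and $\rho(G_{t_0})=\Gamma$. If $x$ lies in the fiber over $s$, then $\rho^{-1}(\Gamma_x)$ contains $G_x$ and has index $e$ in $G_{t_0}$. Therefore
\[
B\circ w=w_0\circ B_0,\qquad \deg w_0=e,\quad \deg B_0=N .
\]
By Theorem \ref{thm:ritt}, one of the right factors $w$ and $B_0$ of $F$ is a Dickson composite. This contradicts the assumption that $F$ is trimmed. So $K^{(\infty)}=V$.

\smallskip
\emph{Type (Q).} The group $K$ acts irreducibly on each $S_s$, through a surjection $K\to S_3$. Call two elements of $R_h$ equivalent if these surjections have the same kernel. The equivalence classes form a block system. Suppose that they have size $N>1$.

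Conjugation on the common quotient of $K$ gives a homomorphism $\rho\colon G_{t_0}\to\Aut(S_3)=S_3$ which extends $G_s\to S_4\to S_3$. So there is a cubic extension $L/\bar k(t_0)$ with $L(s)=\bar k(z)$, where $z$ is as in \eqref{eq:res}. Since $\rho(\sigma_0)^N$ is a transposition, so is $\rho(\sigma_0)$. Thus $t_0$ has two poles in $L$. Its only poles in $\bar k(z)$ are $z=0$ and $z=\infty$, so both are totally ramified in the extension $\bar k(z)/L$, which has degree $N$. By L\"uroth's theorem, $L=\bar k(z^N)$.

Write $s=s(z)$ as in \eqref{eq:res}, and let $\zeta$ be a primitive $N$-th root of unity. We have shown that $B(s(\zeta z))=B(s(z))$. Taking $N$-th roots at $z=\infty$, where $s$ has a double pole, we obtain constants $\omega,c$ with
\[
s(\zeta z)=\omega s(z)+c+O(z^{-2}).
\]
The coefficients of $z^2$, $z$ and $z^{-1}$ give, in turn, $\omega=\zeta^2$, $a=0$ and $\zeta^3=1$. Hence $N=3$ and $s(\zeta z)-\mu=\zeta^2(s(z)-\mu)$. It follows that $B$ is a polynomial in $(X-\mu)^3$, and so $B\circ w$ is a polynomial in
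\[
(X^4+bX)^3=X^3(X^3+b)^3 .
\]
Then $F$ has the right factor $X^3$, a contradiction.

The $K$-modules $S_s$ are therefore pairwise nonisomorphic, and every $K$-submodule of $V$ is a product of some of them. The submodule $K\cap V$ contains $\sigma^{2m}$, which is nontrivial on every fiber. So $V\le K$.

\smallskip
In both types, a normal subgroup of $\overline G$ inside $V$ is a product of some of the $S_s$. These are permuted transitively, so $V$ is minimal normal. A permutation centralizing $V$ preserves each fiber and centralizes $S_s$ on it. The centralizer of $V$ is thus trivial in type (N), and equal to $V$ in type (Q). Hence there is no other minimal normal subgroup.
\end{proof}

\subsection{Recognizing a left factor}
Let $g$ be a further polynomial, let $y\in R_g$, and let $U$ be the image of $G_y$ in $\overline G$.

\begin{proposition}\label{prop:recog}
If $V\not\le U$, then $g$ has a trimmed left factor $F'=h\circ w'$ over $k$, where $w'=w$ or $w'$ is a twin of $w$.
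\end{proposition}

\begin{proof}
The orbits of $\ker(G\to\overline G)$ on $R_g$ form a block system, and so define a left factor $F'$ of $g$. The group $\overline G$ acts on $R_{F'}$ with point stabilizer $U$. By Proposition \ref{prop:kernel}, this action is faithful. Hence $\sigma$ has the same order on $R_F$ and on $R_{F'}$, that is, $\deg F'=me$.

Write $F'=h'\circ w'$, where $w'$ is any indecomposable right factor, and put $m'=\deg h'$ and $e'=\deg w'$. The kernel of $\overline G$ on $R_{h'}$ contains $\sigma^{m'}\neq1$, so it contains $V$. Thus $V$ acts on each fiber of $w'$ as a nontrivial normal subgroup of the geometric monodromy group of $w'$. We claim that $w'$ has the same type and degree as $w$, and that each $S_s$ moves the points of exactly one fiber of $w'$, with different $s$ giving different fibers.

In type (N), the image of $V$ on a fiber is a power of $S$. By Theorem \ref{thm:indec}, $w'$ is of type (N) and this image is the socle of its monodromy group. So exactly one $S_s$ acts nontrivially on the fiber. This defines an equivariant surjection $R_{h'}\to R_h$, whence $m\mid m'$. The automorphism of $S_s$ induced by $\sigma^m$ has order $e$. It commutes with the one induced by $\sigma^{m'}$, which acts as an $e'$-cycle on the fiber of $w'$. Lemma \ref{lem:aut}b), applied to $w'$, gives $e\mid e'$. Since $me=m'e'$, the claim follows.

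In type (Q), Theorem \ref{thm:indec} shows that $e'=2$ or $w'$ is of type (Q), and that the image of $V$ on a fiber has order $e'$. In either case the product of these images has order $2^{2m}=|V|$, so $V$ is the full product. If $e'=2$, then the element of $V$ which is nontrivial on all fibers is central in $\overline G$, contradicting the minimality of $V$. So $e'=4$ and $m'=m$. Now $K$ acts trivially on $R_{h'}$, and the factors of the product are $K$-submodules of $V$ of order $4$. By Proposition \ref{prop:kernel}, they are the $S_s$. This proves the claim. Since $w'$ was arbitrary, $F'$ is trimmed.

The resulting bijection $R_h\to R_{h'}$ is $A$-equivariant, because $A$ acts on $\overline G$ by conjugation, compatibly with both permutation actions. Corresponding roots therefore generate the same field over $k$. After a linear substitution we may assume that $h'=h$ and that the bijection is the identity.

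Fix $s\in R_h$. In type (N), the actions of $A_s$ on the roots of $w(X)-s$ and of $w'(X)-s$ have the same kernel, namely the group of elements which act trivially on $S_s$. So Lemma \ref{lem:aut}c) applies. In type (Q), both cubic resolvent extensions are given by the action of $A_s$ on the involutions of $S_s$, and Lemma \ref{lem:res} applies.
\end{proof}

For part c) of the theorem we need a criterion in terms of kernels.

\begin{lemma}\label{lem:kernels}
Let $w$ be of type (N). If the kernel of $G$ on $R_g$ acts trivially on $R_F$, then $V\not\le U$.
\end{lemma}

\begin{proof}
Replacing $g$ by a left factor can only enlarge $U$. So we may assume that no proper left factor of $g$ satisfies the hypothesis. We may also assume that $G$ is faithful on $R_g$. Write $g=h'\circ w'$ with $w'$ indecomposable, and let $M$ be the kernel of $G$ on $R_{h'}$.

The image of $M$ in $\overline G$ is nontrivial, so it contains $V$. Since $V$ is perfect, so does the image of $M^{(\infty)}$. Hence $w'$ is of type (N). By Scott's lemma, $M^{(\infty)}$ is a product of simple groups which are permuted transitively by $G$, so it is minimal normal. It therefore maps isomorphically onto $V$, and commutes with $Z=\ker(G\to\overline G)$.

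Suppose that $V\le U$. Then every element of $M^{(\infty)}$ can be written as $\alpha\beta$ with $\alpha\in G_y$ and $\beta\in Z$. Here $\beta$ preserves the fiber of $w'$ containing $y$, and centralizes a $2$-transitive group of degree at least $5$ on it. So $\beta$ fixes $y$. Thus $M^{(\infty)}$ fixes $y$, which is absurd.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:coset}a) and b)]
Part a) is trivial if $F$ is linear. Otherwise write $F=h\circ w$ as above. By Proposition \ref{prop:recog}, it suffices to exclude the case $V\le U$.

Since $DG=A$ and $\langle\sigma\rangle$ is transitive on $R_g$, there is an element $\gamma\in D\cap\Phi$ which fixes $y$. Let $s\in R_h$ be fixed by $\gamma$. We claim that some element of $\gamma S_s$ has no fixed point in the fiber over $s$. In type (N), this is Lemma \ref{lem:der}. In type (Q), $\gamma$ normalizes the group generated by the $4$-cycle $\sigma^m$, so it acts on the fiber inside a dihedral group of order $8$. The coset $\gamma S_s$ then induces either the Klein four-group or a set containing a $4$-cycle, and the claim follows.

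As $V$ is the full product of the $S_s$, there is a $\nu\in V$ such that $\gamma\nu$ has no fixed point in $R_F$. If $V\le U$, we can lift $\nu$ to $G_y$. We obtain an element of $\Phi$ which fixes $y$ and has no fixed point in $R_F$, hence none in $R_f$. This contradiction proves a).

For b), write $g=E\circ v_0$, with $E$ trimmed and $v_0$ a Dickson composite. By Lemma \ref{lem:trim}, $F'$ is a left factor of $E$, so $\deg F\le\deg E$. Interchanging $f$ and $g$ gives equality. Hence $v$ and $v_0$ differ by a linear polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coset}c)]
Write $f_i=F_i\circ u_i$, where $u_i$ has solvable monodromy and the largest possible degree. If $F_i$ is not linear, then it is trimmed and its indecomposable right factor is of type (N). In that case let $V_i$ be the perfect group provided by Proposition \ref{prop:kernel}.

Let $N_i$ and $N_g$ be the kernels of $G$ on $R_{F_i}$ and $R_g$. Call $i$ \emph{good} if $N_g\le N_i$, and \emph{bad} otherwise. By Lemma \ref{lem:kernels} and Proposition \ref{prop:recog}, $f_i$ has the required form for every good $i$. Suppose that some $\gamma\in\Phi$ fixes a point of $R_g$, but no point of $R_{f_i}$ for any good $i$.

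Put $P=N_g^{(\infty)}$. For good $i$, the group $N_g$ acts on $R_{f_i}$ through a solvable group, so $P$ acts trivially there. It is therefore enough to find an element of $\gamma P$ without fixed points in $R_{F_j}$ for all bad $j$, as this contradicts the covering hypothesis.

Suppose that $N_i=N_j$ for two bad indices. Then $\deg F_i=\deg F_j$, this being the order of $\sigma$ modulo $N_i$. Lemma \ref{lem:kernels} and Proposition \ref{prop:recog} show that $F_i$ and $F_j$ are matched up to a linear substitution, so they have the same permutation character on $A$. We may thus keep only one bad index for each kernel. Number these indices $1,\dots,l$ in such a way that $|N_1|\ge\dots\ge|N_l|$.

For $i<j\le l$, the group $N_i$ is not contained in $N_j$, so its image on $R_{F_j}$ contains $V_j$. The same holds for $N_g$, and hence for $P$. Taking iterated commutators and using that $V_j$ is perfect, we see that the image of
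\[
P_j=P\cap N_1\cap\dots\cap N_{j-1}
\]
on $R_{F_j}$ contains $V_j$. By Lemma \ref{lem:der}, applied on each fixed fiber, every coset of $P_j$ in $A$ contains an element without fixed points in $R_{F_j}$. Now multiply $\gamma$ successively by suitable elements of $P_1,\dots,P_l$. The $j$-th step removes the fixed points in $R_{F_j}$ and does not change the action on $R_{F_1},\dots,R_{F_{j-1}}$. This gives the required element.
\end{proof}

\section{Cancellation: Proof of Theorem \ref{thm:cancel}}

The condition is clearly sufficient. Assume that $g$ and $F\circ u$ have the same value set. The polynomial $w$ has no twin. So Theorem \ref{thm:coset}, with $F'$ as in Proposition \ref{prop:recog}, gives $g=F\circ v$ for a Dickson composite $v$. By symmetry it suffices to prove that $v(\F_q)\subseteq u(\F_q)$.

Suppose not. Let $\Phi$ be the Frobenius coset and fix $x\in R_F$. By Lemma \ref{lem:cheb}, applied over $\F_q(x)$, there is a $\gamma\in\Phi$ which fixes $x$ and a root of $v(X)-x$, but no root of $u(X)-x$. The stabilizer
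\[
V_x\cong A_{e-1}\times A_e^{\,m-1}
\]
is perfect, since $e\ge6$. Let $H$ be its preimage in $G$, and put $P=H^{(\infty)}$. Then $P$ maps onto $V_x$. It acts trivially on the roots of $u(X)-x$ and $v(X)-x$, because $u$ and $v$ have solvable monodromy.

Apply Lemma \ref{lem:der} to the other $e-1$ points in the fiber containing $x$, and to every other fiber fixed by $\gamma$. We obtain an element of $\gamma P$ whose only fixed point in $R_F$ is $x$. It has a fixed point in $R_{F\circ v}$ and none in $R_{F\circ u}$. For large $q$ this contradicts Lemma \ref{lem:cheb}. \qed

\section{Explicit examples}

\subsection{A covering which needs a quartic}\label{sec:quartic}
The quartic in the following proposition has monodromy group $S_4$, so it is not a Dickson composite. By Chebotarev's theorem, infinitely many primes satisfy the hypothesis.

\begin{proposition}
Let $p\equiv1\pmod3$ be a prime modulo which $2$ is neither a square nor a cube. Then the value sets of
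\[
2X^2-1,\qquad 2X^3,\qquad 4X^3,\qquad (X^3+1)^2-1,\qquad 3X^4-4X^3
\]
cover $\F_p$. If $p$ is large, those of the first four polynomials do not.
\end{proposition}

\begin{proof}
An element $t\in\F_p$ is missed by the first three polynomials if and only if $t$ is a nonzero cube and $t+1=s^2$ with $s\in\F_p^\times$. As $t=(s-1)(s+1)$, such a $t$ is missed by the fourth if and only if $s+1$ is not a cube. For large $p$, elements $s$ with these properties exist by Weil's bound for character sums.

Let $t$ be such an element. The substitution $Y=1/X$ turns $3X^4-4X^3=t$ into $tY^4+4Y-3=0$. After rescaling, the cubic resolvent of this equation is $Z^3+3tZ-2t$. Its roots are distinct, and they are the elements $\theta-t/\theta$ with $\theta^3=t(s+1)$. Since $t(s+1)$ is not a cube, Frobenius permutes them cyclically. So Frobenius acts as a $3$-cycle on the roots of the quartic, and fixes one of them.
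\end{proof}

For $p=13$, the first four polynomials miss only $t=8$, which is the value of the quartic at $6$.

\subsection{Dickson factors with different value sets}\label{sec:quintic}
The next example shows that the common left factor in Corollary \ref{cor:Q}b) cannot always be cancelled at a given prime.

\begin{proposition}
Let $u=D_5(X,-3)-18=X^5+15X^3+45X-18$. For every prime $p\equiv4\pmod{15}$, the polynomials $u(X)^3$ and $X^3$ have the same value set on $\F_p$, although $u$ does not permute $\F_p$.
\end{proposition}

\begin{proof}
Since $5\mid p+1$, the polynomial $u$ is not a permutation of $\F_p$. Put
\[
\Delta(s)=(s+18)^2-4(-3)^5=s^2+36s+36^2 .
\]
If $\Delta(s)$ is a square in $\F_p$, possibly $0$, then $s+18=z+(-3)^5/z$ for some $z\in\F_p^\times$. As $5\nmid p-1$, we have $z=y^5$ with $y\in\F_p^\times$, and hence $s=u(y-3/y)$.

Let $\omega\in\F_p$ be a primitive cube root of unity. Then
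\[
\Delta(s)\,\Delta(\omega s)\,\Delta(\omega^2s)=(s^3-36^3)^2 ,
\]
so at least one of the three factors is a square. Thus one of $s,\omega s,\omega^2s$ is a value of $u$, and $s^3$ is a value of $u(X)^3$.
\end{proof}

\end{document}
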